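\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\BH}{\mathcal{B(H)}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\F}{\mathbb{F}_{2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vt}{\,\overline{\otimes}\,}
\allowdisplaybreaks
\begin{document}
\title[II$_1$ factors as Banach spaces]{A continuum of II$_1$ factors that are not isomorphic as Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct (i) a II$_1$ factor with separable predual that is not isomorphic to $\BH$ as a Banach space, (ii) a continuum of such factors, none of which is a linear quotient of another, and (iii) a continuum of Connes embeddable II$_1$ factors with pairwise non-isomorphic preduals. Parts (i) and (ii) use the theorems $\mathrm{MIP}^{*}=\mathrm{RE}$ and $\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}$, respectively. Part (iii) uses neither.
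\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\mathcal{H}$ denotes a separable, infinite dimensional, complex Hilbert space and $\R$ denotes the hyperfinite II$_1$ factor. The word {\it isomorphic} means linearly homeomorphic. Isomorphisms of algebras are called $*$-isomorphisms.

Boedihardjo \cite{Boedihardjo} showed that arguments from the theory of Banach spaces can survive when a Banach space is replaced by an operator and a bounded map by an intertwiner. He carried over two of them. One is the counting argument by which Johnson and Szankowski \cite{JS} ruled out complementably universal spaces. The other is the passage from finite representability to an exact embedding in an ultraproduct. For (III) below, we apply the first to families of operators that generate II$_1$ factors; one step in the proofs of (I) and (II) resembles the second. In both cases, a bounded map between the associated Banach spaces turns out to meet some of the same obstructions as an intertwiner. We obtain
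\begin{enumerate}[(I)]
\item a II$_1$ factor with separable predual that is not isomorphic to $\BH$, nor to any quotient of $\BH$;
\item a family of $2^{\aleph_0}$ II$_1$ factors $N_\alpha$ with separable preduals such that, for $\alpha\neq\beta$, no bounded linear map sends $N_\beta$ onto $N_\alpha$, and $L_p(N_\alpha)$ is not crudely finitely representable in $L_p(N_\beta)$ for any $1\leq p<\infty$, $p\neq2$; and
\item an explicit family of $2^{\aleph_0}$ Connes embeddable II$_1$ factors whose preduals are pairwise non-isomorphic.
\end{enumerate}

The earlier results on the isomorphism problem point the other way. By the work of Christensen and Sinclair \cite{CS} and of Robertson and Wassermann \cite{RW}, every infinite dimensional injective von Neumann algebra with separable predual is isomorphic to $\ell_\infty$ or to $\BH$. Pisier \cite{Pisier} proved that a Connes embeddable II$_1$ factor with separable predual and the weak$^*$ positive approximation property is isomorphic to $\BH$. This includes the free group factors. To our knowledge, it was open whether there is any third isomorphism type. By (I) there is one, and by (II) there are as many as there can be.

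Kirchberg \cite{Kirchberg} (see also \cite[Theorem 1.1]{OzawaQWEP}) proved that the Connes embedding problem is equivalent to asking whether every noncommutative $L_1$ space is finitely representable in the trace class. Its negative solution \cite{JNVWY} thus rules out embeddings with distortion close to $1$. For (I) we have to rule out every finite distortion.

For preduals and $L_p$ spaces, the hyperfinite semifinite case is classified in \cite{HRS}, and approximation properties give further invariants; see \cite{Szankowski,LdlS,Pisier,HX}. Result (III) is a linear counterpart of the theorems of Ozawa \cite{OzawaUniv} and of Nicoara, Popa and Sasyk \cite{NPS} that no separable II$_1$ factor is universal. Their proofs also count points in a separable space, but they concern $*$-homomorphisms.

In Section 2, we adapt the counting argument of \cite[Lemma 2.5]{Boedihardjo} to preduals and obtain (III) (see Corollary \ref{cor:preduals}). In Section 3, we pass from crude finite representability to projections in a tracial ultraproduct and obtain (I) and (II) (see Theorems \ref{thm:one} and \ref{thm:many}). The two sections are independent.

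We first fix terminology and state the known results that we use.

\subsection*{A. Von Neumann algebras}
A {\it tracial algebra} is a von Neumann algebra $M$ with a faithful normal tracial state, always denoted by $\tau$. Its predual is $L_1(M)$, with the pairing $\tau(xy)$. It is {\it Connes embeddable} if it admits a trace preserving embedding into a tracial ultrapower of $\R$.

A II$_1$ factor $N$ is {\it McDuff} if it is $*$-isomorphic to $N\vt\R$. In that case every nonzero corner $eNe$ is $*$-isomorphic to $N$. Hence $L_p(N)$ contains an isometric copy of $\ell_p^m(L_p(N))$ for every $m$.

A {\it measurement} is a finite family of projections with sum $1$. A {\it game} $G$ consists of finite sets $\mathsf{X},\mathsf{A}$ and rational numbers $c(x,y,a,b)$, where $x,y\in\mathsf{X}$ and $a,b\in\mathsf{A}$. A {\it strategy} in $M$ is a choice of a measurement $(p^x_a)_{a\in\mathsf{A}}$ in $M$ for each $x\in\mathsf{X}$. Its {\it value} is
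\[\sum_{x,y,a,b}c(x,y,a,b)\,\tau(p^x_ap^y_b).\]
We write $\omega_M(G)$ for the supremum of the values of all strategies in $M$.

The first theorem below is the negative solution of the Connes embedding problem, in the equivalent form given in \cite{KPS}.
\begin{theorem}[\cite{JNVWY}, \cite{KPS}]\label{thm:re}
There exist a game $G$ and a tracial algebra $M$ with separable predual such that $\omega_M(G)>\omega_{\R}(G)$.
\end{theorem}
The second is Lin's theorem $\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}$ for synchronous games. We state it in terms of traces, which describe the synchronous commuting operator strategies \cite{PSSTW}; compare \cite{AM}. It is used only for (II).
\begin{theorem}[\cite{Lin}]\label{thm:core}
There is an algorithm that assigns a game $G$ to each Turing machine with the following properties. If the machine does not halt, then $G$ has a strategy of value $1$ in some tracial algebra. If the machine halts, then $\omega_M(G)\leq\frac12$ for every tracial algebra $M$.
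\end{theorem}
We also need Connes' inequality for spectral projections, combined with the Powers--St{\o}rmer inequality.
\begin{lemma}[\cite{Connes}, Section 1.2]\label{lem:connes}
Let $N$ be a tracial algebra, let $h\in L_1(N)$ be positive with $\tau(h)=1$, and let $e_t$ be the spectral projection of $h$ for $(t,\infty)$. For every unitary $u\in N$,
\[\int_0^\infty\|ue_t-e_tu\|_2^2\,dt\leq2\|uh-hu\|_1^{1/2}.\]
\end{lemma}

\subsection*{B. Banach spaces}
A Banach space $X$ is {\it $\lambda$-representable} in $Y$ if for each finite dimensional subspace $E\subset X$ there is a linear map $T:E\to Y$ with $\|x\|\leq\|Tx\|\leq\lambda\|x\|$ for $x\in E$. It is {\it finitely representable} in $Y$ if this holds for all $\lambda>1$, and {\it crudely finitely representable} in $Y$ if it holds for some $\lambda$. A II$_1$ factor $N$ contains all matrix algebras, so the Schatten class $S_p$ is finitely representable in $L_p(N)$.
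\begin{lemma}\label{lem:quot}
Let $M$ and $N$ be von Neumann algebras. If a bounded linear map sends $N$ onto $M$, then $M_*$ is crudely finitely representable in $N_*$.
\end{lemma}
\begin{proof}
The adjoint map embeds $M_*\subset M^*$ isomorphically into $N^*=(N_*)^{**}$. By local reflexivity, $(N_*)^{**}$ is finitely representable in $N_*$.
\end{proof}
The next lemma is needed only for the assertions about $p>1$.
\begin{lemma}\label{lem:p}
Let $M$ and $N$ be tracial algebras and let $1\leq p<\infty$, $p\neq2$. If $L_p(M)$ is finitely representable in $L_p(N)$, then $L_1(M)$ is finitely representable in $L_1(N)$.
\end{lemma}
\begin{proof}
The space $L_p(M)$ embeds isometrically in an ultrapower $L_p(N)^{\mathscr{U}}$. By Raynaud's theorem \cite{Raynaud}, this ultrapower is isometric to $L_p(\mathcal{N})$, where $\mathcal{N}$ is the von Neumann algebra with predual $L_1(N)^{\mathscr{U}}$.

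We use Yeadon's theorem \cite{Yeadon} in the general form proved in \cite{JRS}. For $1\leq p<\infty$, $p\neq2$, it says that $L_p(M)$ embeds isometrically in $L_p(\mathcal{N})$ if and only if there are a normal Jordan monomorphism $J:M\to\mathcal{N}$ and a normal state $\varphi$ on $\mathcal{N}$ such that $\varphi\circ J=\tau$ and the density of $\varphi$ commutes with $J(M)$. This condition does not involve $p$. So $L_1(M)$ embeds isometrically in $L_1(N)^{\mathscr{U}}$.
\end{proof}

\section{Universal Banach spaces and preduals of factors}
The preduals of the Connes embeddable II$_1$ factors are finitely representable in one another, so finite representability cannot separate them. We approach them through a universality question.
\begin{problem}\label{pr:univ}
Is there a separable Banach space that contains a complemented isomorphic copy of every separable predual of a Connes embeddable II$_1$ factor?
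\end{problem}
The factors that answer this question are twisted group algebras, as in \cite{NPS}. Let $\Gamma$ be the group of $5\times5$ matrices over $\F[t]$ of the form
\[\begin{pmatrix}1&a&z\\0&g&b\\0&0&1\end{pmatrix},\qquad g\in SL_3(\F[t]).\]
We number the rows and columns from $0$ to $4$ and write $e_{ij}(f)=I+fE_{ij}$ for the elementary matrices. The subgroup $Z=\{e_{04}(f):f\in\F[t]\}$ is central, and it has $2^{\aleph_0}$ characters. A character $\alpha$ of $Z$, extended by zero, is a trace $\tau_\alpha$ on $\Gamma$. Let $\pi_\alpha$ be its GNS representation and put $M_\alpha=\pi_\alpha(\Gamma)''$.

Every nontrivial conjugacy class of $\Gamma/Z$ is infinite. Indeed, if $g\neq I$, then $g$ is not scalar, so it fails to commute with some $E_{ij}$, $i\neq j$, and its conjugates by the matrices $e_{ij}(f)$ are distinct. If $g=I$ and $(a,b)\neq0$, then $(a,b)$ has an infinite orbit under the elementary matrices. Thus $M_\alpha$, which is a twisted group von Neumann algebra of $\Gamma/Z$, is a II$_1$ factor.

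It is also Connes embeddable. Reduce $\Gamma$ modulo $t^m$. On the image of $Z$ take the character that agrees with $\alpha$ on polynomials of degree less than $m$, and extend it by zero. The resulting traces of finite quotients of $\Gamma$ converge pointwise to $\tau_\alpha$.
\begin{theorem}\label{thm:univ}
Let $X$ be a separable Banach space. There are only countably many characters $\alpha$ for which $L_1(M_\alpha)$ is isomorphic to a complemented subspace of $X$.
\end{theorem}
The counting argument in \cite{JS} and \cite[Lemma 2.5]{Boedihardjo} takes the following form here.
\begin{lemma}\label{lem:count}
Suppose that for every $\epsilon>0$ there is a finitely supported probability measure $\mu$ on $\Gamma$ such that
\begin{equation}\label{eq:disjoint}
\Big|\sum_g\mu(g)\,\tau\big(v(\pi_\alpha(g))\pi_\beta(g)^*\big)\Big|\leq\epsilon\|v\|
\end{equation}
for all $\alpha\neq\beta$ and all bounded linear maps $v:M_\alpha\to M_\beta$. Then the conclusion of Theorem \ref{thm:univ} holds.
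\end{lemma}
\begin{proof}
Assume that for uncountably many $\alpha$ there are bounded maps $A_\alpha:L_1(M_\alpha)\to X$ and $B_\alpha:X\to L_1(M_\alpha)$ with $B_\alpha A_\alpha=I$. After passing to an uncountable subset, we may assume that their norms are bounded by one constant $C$. Take $\mu$ for $\epsilon=1/(2C^2)$.

Since $X$ is separable and $\mu$ has finite support, there are $\alpha\neq\beta$ with
\[\|A_\beta(\pi_\beta(g)^*)-A_\alpha(\pi_\alpha(g)^*)\|<\frac1{2C},\qquad g\in\operatorname{supp}\mu.\]
Put $S=B_\alpha A_\beta$. Then $\|S(\pi_\beta(g)^*)-\pi_\alpha(g)^*\|_1<\frac12$ for these $g$. The adjoint $v=S^*:M_\alpha\to M_\beta$ has norm at most $C^2$, and
\[\operatorname{Re}\tau\big(v(\pi_\alpha(g))\pi_\beta(g)^*\big)=\operatorname{Re}\tau\big(\pi_\alpha(g)S(\pi_\beta(g)^*)\big)>\tfrac12,\qquad g\in\operatorname{supp}\mu.\]
This contradicts (\ref{eq:disjoint}).
\end{proof}
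The two arguments correspond as follows.
\begin{center}
\begin{tabular}{ll}
\cite[Lemma 2.5]{Boedihardjo}&Lemma \ref{lem:count}\\[4pt]
the operator $S_\alpha$&the representation $\pi_\alpha$\\
the universal operator $T$&the universal space $X$\\
the projection $P_\alpha$&the idempotent $A_\alpha B_\alpha$\\
the test vectors $x_i^\alpha$&the vectors $A_\alpha(\pi_\alpha(g)^*)$\\
intertwiners are compact&inequality (\ref{eq:disjoint})
\end{tabular}
\end{center}

It remains to prove (\ref{eq:disjoint}) for maps that are merely bounded. We compare averages over larger and larger sets by a telescoping sum, as in \cite{Szankowski} and in Lafforgue's strong property (T) \cite{Lafforgue,LdlS}. The way in which we enlarge products of averages over elementary subgroups is modeled on Oppenheim's argument \cite{Oppenheim}. Since $v$ need not be completely bounded, each step is carried out inside an abelian subgroup.

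For $\xi$ in the group algebra $\C[\Gamma]$, put
\[\tn{\xi}=\sup\Big|\sum_g\xi(g)\,\tau\big(v(\pi(g))\sigma(g)^*\big)\Big|.\]
The supremum is over all unitary representations $\pi$ of $\Gamma$ in a unital $C^*$-algebra $\mathcal{A}$, all unitary representations $\sigma$ of $\Gamma$ in a tracial algebra $M$, and all linear contractions $v:\mathcal{A}\to M$.
\begin{lemma}\label{lem:norm}
The seminorm $\tn{\cdot}$ has the following properties.
\begin{enumerate}[(a)]
\item $\tn{\kappa\xi\kappa'}\leq\tn{\xi}$ for finitely supported probability measures $\kappa,\kappa'$.
\item It is invariant under the anti-automorphisms of $\Gamma$.
\item If $\xi$ is supported on a finite abelian subgroup $F$, then $\tn{\xi}\leq\max_{\chi\in\widehat{F}}|\chi(\xi)|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), we may assume that $\kappa$ and $\kappa'$ are group elements $g$ and $g'$. Replace $v$ by the contraction $x\mapsto\sigma(g)^*v(\pi(g)x\pi(g'))\sigma(g')^*$. For (b), pass to the opposite algebras.

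For (c), write $\sigma(g)=\sum_\chi\chi(g)q_\chi$ for $g\in F$, where $(q_\chi)$ is a measurement. The sum to be estimated equals
\[\sum_\chi\tau\big(v(x_\chi)q_\chi\big),\qquad x_\chi=\sum_{g\in F}\xi(g)\overline{\chi(g)}\pi(g).\]
By the spectral theorem, $\|x_\chi\|\leq\max_{\psi\in\widehat F}|\psi(\xi)|$. Finally, $\sum_\chi\tau(q_\chi)=1$.
\end{proof}
For a finite subgroup $F$, let $[F]\in\C[\Gamma]$ be the uniform probability measure on $F$. Put $U_{ij}(a)=\{e_{ij}(f):\deg f<a\}$, and abbreviate $[U_{ij}(a)]$ to $[ij;a]$.
\begin{lemma}\label{lem:move}
Let $i,j,k$ be distinct indices such that $e_{ij}(1),e_{jk}(1)\in\Gamma$. If $1\leq L\leq\min(a,b)$ and $L-1\leq c\leq a+b-L-1$, then
\[\tn{[ij;a]\,\big([ik;c]-[ik;c+1]\big)\,[jk;b]}\leq2^{-L/2}.\]
The same bound holds with the two outer factors interchanged.
\end{lemma}
\begin{proof}
Choose $r,s\geq0$ with $r+L\leq a$, $s+L\leq b$ and $r+s+L-1=c$. For $\deg f<L$, put $w(f)=e_{ij}(t^rf)e_{jk}(t^sf)$. The matrices $e_{ik}(\cdot)$ commute with $e_{ij}(\cdot)$ and $e_{jk}(\cdot)$, and
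\begin{equation}\label{eq:w}
w(f)w(f')=w(f+f')\,e_{ik}(t^{r+s}ff').
\end{equation}
The right side is symmetric in $f$ and $f'$. So the $w(f)$ and $U_{ik}(c+L)$ generate a finite abelian group $F$. Let
\[\xi=2^{-L}\sum_{\deg f<L}w(f)\big([ik;c]-[ik;c+1]\big).\]
The two factors of $w(f)$ are absorbed by $[ij;a]$ and $[jk;b]$. Hence the element to be estimated is $[ij;a]\,\xi\,[jk;b]$, and by Lemma \ref{lem:norm} it suffices to bound $|\chi(\xi)|$ for $\chi\in\widehat{F}$.

Put $\psi(f)=\chi(e_{ik}(f))\in\{\pm1\}$. We have $\chi(\xi)=0$ unless $\psi=1$ in degrees less than $c$ and $\psi(t^c)=-1$. In that case, (\ref{eq:w}) gives
\[|\chi(\xi)|^2=2^{-2L}\sum_{f,f'}\chi(w(f+f'))\overline{\chi(w(f))}=2^{-2L}\sum_{f'}\chi(w(f'))\sum_f\psi(t^{r+s}ff').\]
If $f'\neq0$, then the character $f\mapsto\psi(t^{r+s}ff')$ takes the value $-1$ at $f=t^{L-1-\deg f'}$, so the inner sum vanishes. Thus $|\chi(\xi)|^2=2^{-L}$. For the last assertion, apply the anti-automorphism $g\mapsto g^{-1}$.
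\end{proof}
\begin{proposition}\label{prop:chain}
There are finitely supported probability measures $\mu_n$ on $\Gamma$, $n\geq4$, such that $\mu_n=[04;n]\mu_n$ and $\sum_n\tn{\mu_{n+1}-\mu_n}<\infty$.
\end{proposition}
\begin{proof}
Fix $n\geq4$. A {\it move} in a product of probability measures replaces $[ik;c]$ by $[ik;c+1]$, or conversely, where this factor stands between $[ij;a]$ and $[jk;b]$ in either order, and where
\[a,b,c\geq n,\qquad c\leq a+b-n+2.\]
By Lemma \ref{lem:move} with $L=n-3$, a move changes the product by at most $2^{-(n-3)/2}$. Write $\xi\sim\xi'$ if $\tn{\xi-\xi'}\leq Cn2^{-n/2}$ for an absolute constant $C$.

{\it Step 1.} Let $H_n$ be the group $U_{12}(n)U_{13}(2n)U_{23}(n)$. Let $K_n=uH_nu^{-1}$, where $u\in\Gamma$ is the permutation matrix that exchanges the indices $1$ and $3$. Thus $K_n=U_{32}(n)U_{31}(2n)U_{21}(n)$. We claim that
\begin{equation}\label{eq:HK}
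[H_n][K_n]\sim[H_{n+1}][K_n]\sim[H_{n+1}][K_{n+1}].
\end{equation}
Let $\kappa$ be $[K_n]$ or $[K_{n+1}]$, so that $\kappa=[21;n]\kappa=[32;n]\kappa$. Consider
\[[12;n]\,[13;c]\,[23;b]\,[21;n]\,\kappa,\]
which equals $[H_n]\kappa$ when $(c,b)=(2n,n)$. A sequence of $2n+1$ moves takes $(c,b)$ along the path
\[(2n,n)\to(2n,2n)\to(2n+2,2n)\to(2n+2,n+1).\]
The set $U_{12}(n)U_{13}(2n+2)U_{23}(n+1)$ is a group. So the final product can be rewritten as
\[[23;n+1]\,[13;2n+2]\,[12;n]\,[32;n]\,\kappa.\]
One more move replaces $[12;n]$ by $[12;n+1]$ and gives $[H_{n+1}]\kappa$. Hence $[H_n]\kappa\sim[H_{n+1}]\kappa$.

With $\kappa=[K_n]$, this is the first half of (\ref{eq:HK}). For the second half, take $\kappa=[K_{n+1}]$ and apply the anti-automorphism $g\mapsto ug^{-1}u^{-1}$.

{\it Step 2.} Let $V(a_1,a_2,a_3)$ be the abelian group $U_{01}(a_1)U_{02}(a_2)U_{03}(a_3)$, and let $K$ be $K_n$ or $K_{n+1}$. Consider the products
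\begin{equation}\label{eq:V}
[H_{n+1}]\,[V(a_1,a_2,a_3)]\,[K],\qquad n\leq a_j\leq3n+3,\quad\max_ja_j\geq3n.
\end{equation}
Suppose that $a_i\geq3n$, $j\neq i$ and $a_j\leq3n+2$. Then one move increases $a_j$ by $1$. Indeed, we can insert $[ij;n]$ next to $[H_{n+1}]$ if $i<j$, and next to $[K]$ if $i>j$, without changing the product. We then order the three commuting factors of $[V(a_1,a_2,a_3)]$ so that $[0j;a_j]$ stands between $[ij;n]$ and $[0i;a_i]$.

It follows that at most $3(2n+3)$ moves lead from any product in (\ref{eq:V}) to the one with $a_1=a_2=a_3=3n+3$. So, for fixed $K$, any two of these products are related by $\sim$.

{\it Step 3.} The group $V_n^+=V(n,2n,3n)$ is normalized by $H_n$, and $V_n^-=V(3n,2n,n)$ is normalized by $K_n$. Put $\nu_n=[H_n][K_n][V_n^-]$. By Steps 1 and 2,
\begin{align*}
\nu_n&\sim[H_{n+1}][K_n][V_n^-]=[H_{n+1}][V_n^-][K_n]\\
&\sim[H_{n+1}][V_{n+1}^+][K_n]=[V_{n+1}^+][H_{n+1}][K_n]\\
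&\sim[V_{n+1}^+][H_{n+1}][K_{n+1}]=[H_{n+1}][V_{n+1}^+][K_{n+1}]\\
&\sim[H_{n+1}][V_{n+1}^-][K_{n+1}]=\nu_{n+1}.
\end{align*}
Reflection of matrices in the antidiagonal is an anti-automorphism of $\Gamma$. It sends $e_{ij}(f)$ to $e_{4-j,4-i}(f)$. Let $\nu_n'$ be the image of $\nu_n$, so that $\nu_n'\sim\nu_{n+1}'$. Since $V_n^-$ contains $U_{01}(n)$ and $U_{03}(n)$, we have $\nu_n=\nu_n[01;n]$ and $\nu_n'=[14;n]\nu_n'$. Define
\[\mu_n=\nu_n\,[04;n]\,\nu_n'.\]
One move replaces $[04;n]$ by $[04;n+1]$, and therefore $\mu_n\sim\mu_{n+1}$. Finally, $\mu_n=[04;n]\mu_n$ because $Z$ is central.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:univ}]
Let $\alpha\neq\beta$, let $v:M_\alpha\to M_\beta$ be bounded, and put $m(g)=\tau(v(\pi_\alpha(g))\pi_\beta(g)^*)$. Then $m(zg)=\alpha(z)\overline{\beta(z)}m(g)$ for $z\in Z$. For large $k$, the characters $\alpha$ and $\beta$ differ on $U_{04}(k)$, and so $\sum_g\mu_k(g)m(g)=0$. Hence, for every $n\geq4$,
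\[\Big|\sum_g\mu_n(g)m(g)\Big|\leq\|v\|\sum_{k\geq n}\tn{\mu_{k+1}-\mu_k}.\]
The last sum does not depend on $\alpha$ or $\beta$, and it tends to $0$. So Lemma \ref{lem:count} applies.
\end{proof}
Taking $X=L_1(M_\beta)$, we see that each isomorphism class contains only countably many of the spaces $L_1(M_\alpha)$.
\begin{corollary}\label{cor:preduals}
Problem \ref{pr:univ} has a negative answer. Among the Connes embeddable II$_1$ factors $M_\alpha$ there are $2^{\aleph_0}$ whose preduals are pairwise non-isomorphic.
\end{corollary}

\section{Finite representability and ultraproducts}
An isomorphism between von Neumann algebras need not be weak$^*$ continuous. For instance, $\R$ is isomorphic to $\BH$, but their preduals are not isomorphic. So Section 2 does not answer the main question.
\begin{problem}\label{pr:iso}
Is every II$_1$ factor with separable predual isomorphic to $\BH$? If not, how many isomorphism types are there?
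\end{problem}
By Lemma \ref{lem:quot}, isomorphic algebras do have preduals that are crudely finitely representable in each other. We show that for suitable factors this is enough to recover the values of all games.

For a tracial algebra $M\neq\C$ with separable predual, put
\[\widehat{M}=\big(M^{\overline{\otimes}\Z}\rtimes\Z\big)\vt\R,\]
where $\Z$ acts by the shift. The crossed product is a II$_1$ factor. Indeed, the shift is ergodic, so a central element lies in $L(\Z)$. An element of $L(\Z)$ that commutes with a nonscalar element of one copy of $M$ is a scalar. Thus $\widehat{M}$ is a McDuff factor with separable predual, and $L_p(\widehat{M})$ contains $L_p(M^{\overline{\otimes}k})$ isometrically for every $k$.
\begin{theorem}\label{thm:rigid}
Let $N$ be a McDuff factor and let $1\leq p<\infty$, $p\neq2$. If $L_p(\widehat{M})$ is crudely finitely representable in $L_p(N)$, then $\omega_M(G)\leq\omega_N(G)$ for every game $G$.
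\end{theorem}
The first step removes the distortion. It is a tensor power argument in the spirit of James' theorem that $\ell_1$ cannot be distorted. It rests on the familiar fact that a bounded function of many independent variables is almost uncorrelated with one of them.
\begin{lemma}\label{lem:tensor}
Let $Y$ be a Banach space and let $1\leq p<\infty$. Suppose that $L_p(M^{\overline{\otimes}k})$ is $\lambda$-representable in $Y$ for all $k$, with $\lambda$ independent of $k$. Then for every finite dimensional subspace $E\subset L_p(M)$ and every $\epsilon>0$, there are $m\geq1$ and a linear map $T:E\to\ell_p^m(Y)$ such that
\[(1-\epsilon)\|x\|\leq\|Tx\|\leq(1+\epsilon)\|x\|,\qquad x\in E.\]
\end{lemma}
\begin{proof}
Let $D$ be a finite $\epsilon/(2\lambda)$-net in the unit sphere of $E$, and put $d=|D|$. Choose $k$ so that $\lambda^p(d/k)^{1/2}\leq\epsilon/2$. Regard $E^{\otimes k}$ as a subspace of $L_p(M^{\overline{\otimes}k})$, and take $S:E^{\otimes k}\to Y$ with $\|z\|\leq\|Sz\|\leq\lambda\|z\|$.

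Give $D^k$ the uniform probability measure and define
\[f(y_1,\ldots,y_k)=\|S(y_1\otimes\cdots\otimes y_k)\|^p.\]
The $L_p$ norm is multiplicative on elementary tensors, so $1\leq f\leq\lambda^p$. The functions $f_j=\mathbb{E}(f\mid y_j)-\mathbb{E}f$ are the orthogonal projections of $f$ onto mutually orthogonal subspaces of $L_2(D^k)$. Therefore $\sum_j\|f_j\|_2^2\leq\lambda^{2p}$. Choose $j$ with $\|f_j\|_2^2\leq\lambda^{2p}/k$. Since $f_j$ depends only on $y_j$, which takes $d$ values,
\[\|f_j\|_\infty\leq\lambda^p(d/k)^{1/2}\leq\epsilon/2.\]

Put $m=d^{k-1}$ and define
\[Tx=(m\,\mathbb{E}f)^{-1/p}\big(S(y_1\otimes\cdots\otimes y_{j-1}\otimes x\otimes y_{j+1}\otimes\cdots\otimes y_k)\big)_{(y_l)_{l\neq j}\in D^{k-1}}.\]
Since $\mathbb{E}f\geq1$, we have $\|T\|\leq\lambda$. For $x\in D$ we have $\|Tx\|^p=1+f_j(x)/\mathbb{E}f$, and so $|\,\|Tx\|-1|\leq\epsilon/2$. By the choice of $D$, it follows that $|\,\|Tx\|-1|\leq\epsilon$ on the whole unit sphere of $E$.
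\end{proof}
The second step turns almost isometries into projections in an ultraproduct. For $N=\R$, it is a form of Kirchberg's result quoted in the introduction.
\begin{lemma}\label{lem:ultra}
Let $N$ be a McDuff factor. If $L_1(M)$ is finitely representable in $L_1(N)$, then $\omega_M(G)\leq\omega_N(G)$ for every game $G$.
\end{lemma}
\begin{proof}
Let $p_1,\ldots,p_n$ be the projections of a strategy in $M$, and let $E\subset L_1(M)$ be the span of $1,p_1,\ldots,p_n$. For $m\geq2$, choose $T=T_m:E\to L_1(N)$ with
\[(1-1/m)\|x\|_1\leq\|Tx\|_1\leq\|x\|_1.\]
After multiplying $T$ by a unitary of $N$, we may assume that $h=T(1)$ is positive. We suppress the index $m$. The symbol $\approx$ means that the difference tends to $0$ as $m\to\infty$, in the $L_1$ norm in the case of operators.

{\it Step 1: there are projections $q_i\in N$ with $q_ih\approx T(p_i)\approx hq_i$.}
Fix $i$ and put $a=T(p_i)$ and $b=T(1-p_i)$. Then $\|a\|_1+\|b\|_1\leq1$ and $\tau(a)+\tau(b)=\tau(h)\approx1$. Hence $\operatorname{Re}\tau(a)\approx\|a\|_1$ and $\operatorname{Re}\tau(b)\approx\|b\|_1$. Write $a=u|a|$ with $u$ unitary. By the Cauchy--Schwarz inequality,
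\[\|a-|a|\|_1^2\leq\|(u-1)|a|^{1/2}\|_2^2=2\|a\|_1-2\operatorname{Re}\tau(a)\approx0.\]
So $a\approx|a|$, and likewise $b\approx|b|$.

Since $2p_i-1$ is unitary, $\|a-b\|_1\approx1$. Let $q_i$ be the spectral projection of $|a|-|b|$ for $(0,\infty)$. Then
\begin{align*}
1\approx\big\||a|-|b|\big\|_1&=\tau\big((2q_i-1)(|a|-|b|)\big)\\
&=\|a\|_1+\|b\|_1-2\tau((1-q_i)|a|)-2\tau(q_i|b|).
\end{align*}
Thus the last two traces tend to $0$. By the Cauchy--Schwarz inequality again, $(1-q_i)|a|\approx0$ and $q_i|b|\approx0$, and the same holds for their adjoints. Since $h\approx|a|+|b|$, we get $q_ih\approx a\approx hq_i$.

{\it Step 2: $\tau(q_iq_jh)\approx\tau(p_ip_j)$ for all $i,j$.}
The functional $x\mapsto\tau((2q_i-1)Tx)$ has norm at most $1$ on $E$. By the Hahn--Banach theorem, it equals $\tau(yx)$ for a contraction $y\in M$. By Step 1, its value at $2p_i-1$ tends to $1$. Hence
\[\|y-(2p_i-1)\|_2^2\leq2-2\operatorname{Re}\tau(y(2p_i-1))\approx0.\]
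It follows that $\tau((2q_i-1)T(p_j))\approx\tau((2p_i-1)p_j)$. Step 1 also gives $\tau(T(p_j))\approx\|T(p_j)\|_1\approx\tau(p_j)$. Therefore
\[\tau(q_iq_jh)\approx\tau(q_iT(p_j))\approx\tau(p_ip_j).\]

{\it Step 3: passage to a tracial ultraproduct.}
After a perturbation that tends to $0$ in $L_1(N)$, we may assume that $h\geq0$ has finite spectrum and trace $1$. Let $e_l$ run over the distinct nonzero spectral projections of $h$ for the intervals $(t,\infty)$, $t>0$. Let $c_l$ be the length of the interval of those $t$ that give $e_l$. Then $h=\sum_lc_le_l$. Lemma \ref{lem:connes}, with $u=2q_i-1$, gives
\begin{equation}\label{eq:comm}
\sum_lc_l\|q_ie_l-e_lq_i\|_2^2\approx0.
\end{equation}
Let $N_m=\bigoplus_le_lNe_l$, with the tracial state $\tau_m((x_l))=\sum_lc_l\tau(x_l)$. The elements $r_i=(e_lq_ie_l)_l$ are positive contractions in $N_m$, and $\tau_m(r_i)=\tau(q_ih)\approx\tau(p_i)$. Moreover,
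\[\tau(q_iq_jh)-\tau_m(r_ir_j)=\sum_lc_l\,\tau\big(e_lq_i(1-e_l)q_je_l\big)\approx0\]
by (\ref{eq:comm}) and the Cauchy--Schwarz inequality.

In a tracial ultraproduct of the $N_m$ along a free ultrafilter, the $r_i$ thus define positive contractions $\bar r_i$ with
\[\tau(\bar r_i)=\tau(p_i),\qquad\tau(\bar r_i\bar r_j)=\tau(p_ip_j).\]
Since $\tau(\bar r_i-\bar r_i^2)=0$, they are projections. If some of the $p_i$ form a measurement, then the corresponding $\bar r_i$ are orthogonal and have total trace $1$. So the $\bar r_i$ form a strategy with the same value as the given one.

A measurement in a tracial ultraproduct lifts to a sequence of measurements. Hence this value is at most $\sup_m\omega_{N_m}(G)$. Each $N_m$ is a finite direct sum of factors that are $*$-isomorphic to $N$, so $\omega_{N_m}(G)=\omega_N(G)$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Apply Lemma \ref{lem:tensor} with $Y=L_p(N)$. Since $N$ is McDuff, $\ell_p^m(Y)$ embeds isometrically in $Y$. So $L_p(M)$ is finitely representable in $L_p(N)$. By Lemma \ref{lem:p}, we may take $p=1$. Now apply Lemma \ref{lem:ultra}.
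\end{proof}
We can now answer the first part of Problem \ref{pr:iso}.
\begin{theorem}\label{thm:one}
There is a II$_1$ factor $N$ with separable predual such that no bounded linear map sends $\BH$ onto $N$. Moreover, for $1\leq p<\infty$, $p\neq2$, the space $L_p(N)$ is not crudely finitely representable in $S_p$ or in $L_p(\R)$.
\end{theorem}
\begin{proof}
Take $M$ as in Theorem \ref{thm:re}, and let $N=\widehat{M}$. By Theorem \ref{thm:rigid}, $L_p(N)$ is not crudely finitely representable in $L_p(\R)$, and hence not in $S_p$. The first assertion follows from the case $p=1$ and Lemma \ref{lem:quot}.
\end{proof}
The remainder of the section answers the second part.
\begin{theorem}\label{thm:many}
There are II$_1$ factors $N_\alpha$, $\alpha\in\{0,1\}^{\mathbb{N}}$, with separable preduals such that the following hold whenever $\alpha\neq\beta$.
\begin{enumerate}[(i)]
\item For $1\leq p<\infty$, $p\neq2$, the space $L_p(N_\alpha)$ is not crudely finitely representable in $L_p(N_\beta)$.
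\item No bounded linear map sends $N_\beta$, or $\BH$, onto $N_\alpha$.
\end{enumerate}
In particular, the $N_\alpha$ are pairwise non-isomorphic.
\end{theorem}
By Theorem \ref{thm:rigid}, we need many tracial algebras that are separated by games. The use of undecidability to distinguish II$_1$ factors goes back to Goldbring and Hart \cite{GH}; see also \cite{AM}. We adapt the classical proof that an essentially undecidable theory has a continuum of completions (cf.\ \cite{JSoare}).

Let $\Sigma$ be the free product of groups of order two with generators $s_0,s_1,\ldots$, and let $\Omega$ be the compact space of all functions from $\Sigma$ to the closed unit disc. A real function on $\Omega$ is {\it elementary} if it is built from rational constants and the real and imaginary parts of finitely many coordinates by sums, products, maxima and minima. A sequence $(f_l)$ of real functions on $\Omega$ is {\it computable} if an algorithm, given $l$ and $k$, returns an elementary function uniformly within $2^{-k}$ of $f_l$.

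A set is {\it effectively closed} if it equals $\{\varphi:f_l(\varphi)\leq0\text{ for all }l\}$ for a computable sequence $(f_l)$. A sequence of such sets is {\it uniformly} effectively closed if one algorithm serves for all of them. Finite unions, and intersections of uniform sequences, are again effectively closed. We need one standard fact:
\begin{equation}\label{eq:re}
\begin{gathered}
\text{if }(Q_e)\text{ is uniformly effectively closed, then}\\
\{e:Q_e=\emptyset\}\text{ is recursively enumerable.}
\end{gathered}
\end{equation}
Indeed, by compactness, $Q_e$ is empty exactly when $\min_\Omega\max_{l\leq k}f_{e,l}>0$ for some $k$. This minimum can be computed to any precision.

Let $\mathcal{T}\subset\Omega$ be the set of normalized, positive definite, conjugation invariant functions $\varphi$ with $\varphi(s_0)=0$. It is effectively closed, since positivity can be tested on the group ring over $\mathbb{Q}(i)$. For $\varphi\in\mathcal{T}$, let $M_\varphi$ be the tracial algebra generated by the GNS representation. The condition on $s_0$ ensures that $M_\varphi\neq\C$.
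\begin{lemma}\label{lem:eff}
The sets $\{\varphi\in\mathcal{T}:\omega_{\widehat{M}_\varphi}(G)\leq\frac12\}$ are effectively closed, uniformly in the game $G$.
\end{lemma}
\begin{proof}
Realize $\R$ as the group von Neumann algebra of $\Z_2\wr\Z$, and put $\Lambda=(\Sigma\wr\Z)\times(\Z_2\wr\Z)$. For $\varphi\in\Omega$, define $\widehat{\varphi}(g)=\prod_n\varphi(g_n)$ if $g=(g_n)$ lies in the subgroup $\bigoplus_{\Z}\Sigma$, and $\widehat{\varphi}(g)=0$ otherwise. The product is over those $n$ with $g_n\neq1$. If $\varphi\in\mathcal{T}$, then $\widehat{M}_\varphi$ is generated by the GNS representation of the trace $\widehat{\varphi}$ on $\Lambda$.

Every measurement in $\widehat{M}_\varphi$ is a limit, in the $L_2$ norm, of measurements of the form
\begin{equation}\label{eq:dense}
(e^{iy}q_ae^{-iy})_a,
\end{equation}
where $(q_a)$ is a measurement in the rational group ring of $\bigoplus_{\Z}\Z_2$ and $y=y^*\in\mathbb{Q}(i)[\Lambda]$. To see this, first approximate the given measurement by one whose traces are dyadic. Since $\widehat{M}_\varphi$ is a factor, the latter is unitarily conjugate to some $(q_a)$ as above. Write the unitary as an exponential and apply the Kaplansky density theorem to the exponent.

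We can list effectively all strategies made of measurements (\ref{eq:dense}), and the list does not depend on $\varphi$. The value of the $l$-th one is $\operatorname{Re}\widehat{\varphi}(\xi_l)$ for some $\xi_l\in\ell_1(\Lambda)$. The exponential series computes $\xi_l$ to any precision in the $\ell_1$ norm. Since $|\widehat{\varphi}|\leq1$, these values form a computable sequence of functions of $\varphi$. On $\mathcal{T}$, their supremum is $\omega_{\widehat{M}_\varphi}(G)$.
\end{proof}
Fix disjoint recursively enumerable sets $A_0,A_1\subset\mathbb{N}$ such that no recursive set contains $A_0$ and misses $A_1$. For $e\in\mathbb{N}$ and $j\in\{0,1\}$, let $G_e^j$ be the game that Theorem \ref{thm:core} assigns to a machine which halts exactly when $e\in A_j$.

Reserve, in a computable way, a different generator $s\neq s_0$ of $\Sigma$ for each $e$, each $j$, and each pair $(x,a)$ of the game $G_e^j$. Let $W_e^j$ be the set of $\varphi\in\mathcal{T}$ for which the projections $(1+s)/2$ reserved for $G_e^j$ form a strategy of value at least $1$ in $M_\varphi$. It is defined by finitely many rational linear conditions on $\varphi\in\mathcal{T}$, so these sets are uniformly effectively closed. Put
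\[P=\bigcap_e\big(W_e^0\cup W_e^1\big),\qquad Y_e=\{\varphi\in\mathcal{T}:\omega_{\widehat{M}_\varphi}(G_e^0)\leq\tfrac12\}.\]

The effectively closed set $P$ is nonempty. Indeed, for each $e$ there is $j$ with $e\notin A_j$, and then $G_e^j$ has a strategy of value $1$ in some tracial algebra. Take the tensor product of these algebras and $\C^2$. Send the reserved generators to the symmetries of these strategies, send $s_0$ to a symmetry of trace zero, and send all other generators to $1$. The resulting trace on $\Sigma$ lies in $P$.
\begin{lemma}\label{lem:split}
Let $Q,Q'\subset P$ be nonempty and effectively closed. Then there is $e$ such that $Q\cap W_e^0$ and $Q'\cap Y_e$ are both nonempty.
\end{lemma}
\begin{proof}
By (\ref{eq:re}) and Lemma \ref{lem:eff}, the sets
\[B=\{e:Q\cap W_e^0=\emptyset\},\qquad B'=\{e:Q'\cap Y_e=\emptyset\}\]
are recursively enumerable. If $e\in A_0$, then $Y_e=\mathcal{T}$ by Theorem \ref{thm:core}, and so $e\notin B'$. If $e\in A_1$, then $W_e^1=\emptyset$ by the same theorem. In this case $P\subset W_e^0$, and so $e\notin B$.

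Suppose that $B\cup B'=\mathbb{N}$. Enumerate the two sets alternately. The set of those $e$ that first appear in $B$ is then recursive. It contains $A_0$ and misses $A_1$, a contradiction. Any $e\notin B\cup B'$ has the required property.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:many}]
We construct nonempty effectively closed sets $Q_\sigma\subset P$, indexed by the finite binary strings $\sigma$, starting with $Q_\emptyset=P$. Suppose that they are defined for all strings of length $n$. Begin with $Q_{\sigma0}=Q_{\sigma1}=Q_\sigma$. Go through the ordered pairs $(\rho,\rho')$ of distinct strings of length $n+1$, one at a time. For each pair, use Lemma \ref{lem:split} to find $e$, and replace $Q_\rho$ by $Q_\rho\cap W_e^0$ and $Q_{\rho'}$ by $Q_{\rho'}\cap Y_e$.

For $\alpha\in\{0,1\}^{\mathbb{N}}$, compactness gives a trace $\varphi_\alpha\in\bigcap_nQ_{\alpha|n}$. Put $N_\alpha=\widehat{M}_{\varphi_\alpha}$. If $\alpha\neq\beta$, then by construction there is $e$ with
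\[\omega_{M_{\varphi_\alpha}}(G_e^0)\geq1,\qquad\omega_{N_\beta}(G_e^0)\leq\tfrac12.\]
So (i) follows from Theorem \ref{thm:rigid}. Since $S_1$ is finitely representable in $L_1(N_\beta)$, (ii) follows from (i) with $p=1$ and Lemma \ref{lem:quot}.
\end{proof}
\begin{remark}
The factors in Theorems \ref{thm:one} and \ref{thm:many} are not Connes embeddable, since their preduals are not finitely representable in $S_1$. For embeddable factors, Corollary \ref{cor:preduals} excludes only weak$^*$ continuous isomorphisms. We have not decided whether a Connes embeddable II$_1$ factor with separable predual can fail to be isomorphic to $\BH$. The factors $M_\alpha$ of Section 2 are natural candidates.
\end{remark}

\end{document}
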